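\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks]{hyperref}

\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\id}{id}
\newcommand{\hams}{\Ham(\Sigma,\omega)}
\newcommand{\F}{\mathbb{F}_2}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Almost involutions in Hofer geometry]{On almost involutions and the curvature conjecture in Hofer geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed surface $\Sigma$ has Hamiltonian diffeomorphisms of arbitrarily large Hofer norm whose squares have arbitrarily small Hofer norm. Such almost involutions can be arranged along a quasi-geodesic line, for the Hofer length as well as for the positive Hofer length $L^+$. One corollary is that every asymptotic cone of $\hams$ has $2$-torsion, although in positive genus the group itself is torsion free. Another is that $\hams$ admits no coarsely equivariant choice of midpoints. This disproves Savelyev's conjecture that in positive genus $\hams$ is a rough $CAT(0)$ space, together with its natural weakenings. The lower bound is invisible to real valued quasimorphisms. We obtain it from a holomorphic disk in a symmetric product of $\Sigma$, and from the area of mod $2$ chains in a hyperbolic $3$-manifold fibered by punctured projective planes.
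\end{abstract}
\maketitle

\section{Introduction}
In a group with a bi-invariant metric, curvature is tied to the behavior of the squaring map. Left multiplication by $\phi$ moves every point by $\|\phi\|$, and it carries the midpoint of $\id$ and $\phi$ to the midpoint of $\phi$ and $\phi^2$. If $\phi^2$ is close to $\id$, non-positive curvature forces these two midpoints to be close, and so forces $\phi$ to be small.

Savelyev \cite{Sav}, working on the injectivity radius conjecture of \cite{LS}, proved that on a closed surface of positive genus every Hamiltonian loop contracts through loops of smaller positive Hofer length. He read this as a sign of non-positive curvature, and made the preliminary conjecture that $\hams$ is a rough $CAT(0)$ space in the sense of \cite{BF}. There is algebraic evidence as well. The group is torsion free \cite{Pol}, and Atallah--Shelukhin \cite{AS} prove, for a large class of manifolds, that Hamiltonian torsion is either absent or stays away from the identity. The large sup-normed flats of Hofer geometry \cite{Ush, PS1} make one doubt the literal statement of the conjecture. They say nothing against its substance, because normed spaces have perfectly good midpoints.

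In this paper we show that the substance fails, on every closed surface and at every scale: there is no bound of any kind for $\|\phi\|$ in terms of $\|\phi^2\|$. In the language of fibrations, Savelyev's theorem flattens Hamiltonian connections over $S^2$. Our examples are connections over $\mathbb{RP}^2$ with arbitrarily small curvature, whose holonomy along a projective line is arbitrarily far from the identity.

\subsection{Statements}
Throughout, $(\Sigma,\omega)$ is a closed connected surface of genus $g\geq 0$ and area $1$. Hamiltonian vector fields are defined by $\omega(X_H,\cdot)=-dH$. If a path $\gamma$ in $\hams$ is generated by $H$, with each $H_t$ of mean zero, set
\[
L^+(\gamma)=\int_0^1\max_\Sigma H_t\,dt,\qquad L(\gamma)=\int_0^1\big(\max_\Sigma H_t-\min_\Sigma H_t\big)\,dt.
\]
\begin{notation}
We write $\rho^+(\phi)$, respectively $\|\phi\|$, for the infimum of $L^+$, respectively $L$, over paths from $\id$ to $\phi$.
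\end{notation}
Both functions are subadditive and conjugation invariant, and
\[
\rho^+(\phi)\leq\rho^+(\phi)+\rho^+(\phi^{-1})\leq\|\phi\|.
\]
The Hofer metric is $d(\phi,\phi')=\|\phi'\phi^{-1}\|$.

\begin{theorem}\label{thm:main}
For every $\epsilon>0$ there are constants $c,C>0$ and elements $\phi_n\in\hams$, $n\in\mathbb Z$, such that for all $m,n$:
\begin{enumerate}
\item $\|\phi_n^2\|\leq\epsilon$;
\item $\|\phi_0\|\leq\epsilon$ and $\|\phi_{n+1}\phi_n^{-1}\|\leq\epsilon$;
\item $\rho^+(\phi_n\phi_m^{-1})\geq c|n-m|-C$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:scale}
For all $R,\epsilon>0$ there is a $\phi\in\hams$ with $\|\phi\|=R$ and $\|\phi^2\|<\epsilon$.
\end{corollary}

Since $d$ is bi-invariant, an asymptotic cone of $(\hams,d)$ based at $\id$ is a group.

\begin{corollary}\label{cor:cone}
Every asymptotic cone of $\hams$ contains a bi-Lipschitz line through the identity, all of whose other points have order two.
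\end{corollary}

\subsubsection{Consequences for curvature}
The following definition isolates what the usual notions of non-positive curvature have in common. It does not even ask that $\mu(x,y)$ lie between $x$ and $y$.

\begin{definition}
A \emph{\textbf{coarse mean}} on a group $G$ with a bi-invariant pseudo-metric $d$ is a map $\mu:G\times G\to G$ for which the following distances are bounded, uniformly in $u,x,y,y'\in G$ with $d(y,y')\leq 1$:
\[
d\big(\mu(x,y),\mu(y,x)\big),\quad d\big(\mu(ux,uy),u\mu(x,y)\big),\quad d\big(\mu(x,y),\mu(x,y')\big).
\]
\end{definition}

\begin{corollary}\label{cor:curv}
Give $\hams$ either the Hofer metric or the symmetrized positive Hofer distance $\rho^+(\phi'\phi^{-1})+\rho^+(\phi\phi'^{-1})$. Then:
\begin{enumerate}
\item it has no coarse mean;
\item it is not a rough $CAT(k)$ space for any $k\leq0$;
\item none of its asymptotic cones is uniquely geodesic, or is an injective metric space.
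\end{enumerate}
\end{corollary}

\subsubsection{Earlier work and the method}
The known subgroups of the asymptotic cones include abelian groups coming from flats, and free groups coming from egg-beater maps \cite{AG}. Very recently Polterovich--Shelukhin \cite{PS2} showed that single commutators can be arbitrarily large in $\Ham(S^2,\omega)$. To our knowledge, no torsion has been found in these cones before. A homogeneous Hofer Lipschitz quasimorphism cannot prove part (3) of the theorem, since by part (1) it is bounded on the $\phi_n$.

The proof has two halves. The first is a fact about free groups. Kharlampovich--Myasnikov \cite{KM} discovered that commutator length can be bounded on $w^2$ and unbounded on $w$. This recalls L.~C.~Young's curves whose double bounds less than twice the area \cite{You}. In Section \ref{sec:free} we prove the quantitative version that we need, in terms of a quasimorphism with values in an $\F$-vector space. The argument is in the spirit of the bounded diameter lemma of Thurston and Bonahon.

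The second half, in Section \ref{sec:braid}, bounds by Hofer length the number of half twists needed to write a braid. It rests on the monotone links of Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini and Smith \cite{CGHMSS}. The idea that moving large disks in a complicated way costs Hofer energy is not ours; see Khanevsky \cite{Kha} and Morabito \cite{Mor}. The closest precedent is \cite{PS2}, where the conjugation invariant word norm of a free group enters Hofer geometry. We do not use the results of these three papers.

\begin{remark}
The method is special to order two. We do not know whether $\|\phi\|$ is bounded in terms of $\|\phi^3\|$. Nor do we know whether the Hofer completion of $\hams$ contains an exact involution when $g\geq1$.
\end{remark}

\section{One-sided curves and a mod 2 quasimorphism}\label{sec:free}
Let $V$ be an $\F$-vector space with a \emph{seminorm}, that is, a function $|\cdot|\geq0$ with $|0|=0$ and $|v+v'|\leq|v|+|v'|$. A map $q$ from a group to $V$ is a \emph{quasimorphism} if $|q(uv)+q(u)+q(v)|$ is bounded.

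\begin{notation}
We write $v\approx v'$ if $|v+v'|$ is bounded independently of the group elements on which $v$ and $v'$ depend.
\end{notation}

A quasimorphism satisfies $q(1)\approx0$, $q(u^{-1})\approx q(u)$ and $q(vuv^{-1})\approx q(u)$. So for each fixed element $\sigma$ there is a constant $C$ such that
\begin{equation}\label{eq:conj}
|q(\beta)|\leq C(N+1)\quad\text{if $\beta$ is a product of $N$ conjugates of $\sigma$.}
\end{equation}

Let $P$ be $\mathbb{RP}^2$ with $r$ punctures, where $r\geq3$ is fixed so that $P$ has a pseudo-Anosov homeomorphism \cite{AY, Pen}. Its fundamental group is
\[
\Gamma=\langle \alpha,p_1,\dots,p_r\mid \alpha^2=p_1\cdots p_r\rangle,
\]
where $\alpha$ is a one-sided loop and the $p_j$ go around the punctures. This group is free of rank $r$, and we fix a free basis $s_1,\dots,s_r$. Let $\chi:\Gamma\to\pi_1(\mathbb{RP}^2)=\F$ be the natural map. Its kernel is normally generated by the $p_j$.

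Let $\psi$ be an automorphism of $\Gamma$ induced by a pseudo-Anosov homeomorphism, and set
\[
\alpha_n=\psi^n(\alpha),\qquad n\in\mathbb Z.
\]

\begin{lemma}\label{lem:small}
There is an $m_0$ such that, for all $n$, both $\alpha_n^2$ and $\alpha_{n+1}\alpha_n^{-1}$ are products of at most $m_0$ conjugates of the elements $p_j^{\pm1}$.
\end{lemma}
\begin{proof}
The automorphism $\psi$ permutes the conjugacy classes of the $p_j^{\pm1}$. In particular it preserves $\chi$. So $\alpha_0^2$ and $\alpha_1\alpha_0^{-1}$ lie in $\ker\chi$, and are products of such conjugates. Now apply $\psi^n$.
\end{proof}

\begin{proposition}\label{prop:q}
There are a seminormed $\F$-vector space $V$, a quasimorphism $q:\Gamma\to V$ and constants $c,C>0$ such that
\[
|q(\alpha_n\alpha_m^{-1})|\geq c|n-m|-C\quad\text{for all }m,n.
\]
\end{proposition}
\begin{proof}
Let $V$ be the $\F$-vector space with basis the symbols $[u]$, $u\in\Gamma$. Call the vectors $[uv]+[u]+[v]$ and $[s_i]$ \emph{elementary}. They span $V$, and we let $|z|$ be the least number of elementary vectors with sum $z$. Then $q(u)=[u]$ is a quasimorphism. Suppose that $n>m$ and that $[\alpha_n]+[\alpha_m]$ is a sum of $\ell$ elementary vectors. It suffices to bound $\ell$ from below.

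By Thurston's hyperbolization theorem \cite{Thu}, the mapping torus $M$ of our homeomorphism is a complete hyperbolic manifold of finite volume. (Apply the theorem to the orientation cover and use Mostow--Prasad rigidity.) Let $\widehat M$ be its infinite cyclic cover with fundamental group $\Gamma$, and let $\tau$ be the deck transformation inducing $\psi$. Fix a base point $o\in\widehat M$ with lift $\tilde o\in\mathbb H^3$. Let $g_u$ be the geodesic loop at $o$ in the class $u$.

The straight triangle with vertices $\tilde o,u\tilde o,uv\tilde o$ has area at most $\pi$. Its projection to $\widehat M$ has mod $2$ boundary $g_u+g_v+g_{uv}$. The loops $g_{\alpha_n}$ and $\tau^ng_\alpha$ are freely homotopic, so they cobound an annulus made of two straight triangles. The same holds for $m$. Thus there is a mod $2$ chain $S$ in $\widehat M$ with
\begin{equation}\label{eq:chain}
\partial S=\tau^ng_\alpha+\tau^mg_\alpha+z,\qquad \operatorname{area}(S)\leq\pi(\ell+4),
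\end{equation}
where $z$ is a sum of loops $g_{s_i}$. Evaluating $\chi$ on \eqref{eq:chain} gives $\chi(z)=0$.

Remove from $M$ disjoint horospherical cusp neighborhoods that miss the images of $g_\alpha$ and of the $g_{s_i}$. Let $\widehat M_0$ be the preimage of the remaining compact manifold. Choose a smooth function $h:\widehat M_0\to\mathbb R$ with $h\circ\tau=h+1$. It is Lipschitz, with some constant $\Lambda$. Choose $b$ so that $|h|\leq b$ on $g_\alpha$ and on all the $g_{s_i}$.

Each component of $\partial\widehat M_0$ is an annulus whose core is conjugate to some $p_j^{\pm1}$. So $\chi$ vanishes on the boundary, and lifts to a class
\[
\bar\chi\in H^1(\widehat M_0,\partial\widehat M_0;\F).
\]
Since $\widehat M_0$ covers a compact manifold, there is a $\delta>0$ such that each loop in $\widehat M_0$ of length less than $\delta$ is contractible, and each arc of length less than $\delta$ with ends on the boundary can be pushed into the boundary. Hence $\bar\chi$ vanishes on relative cycles of length less than $\delta$.

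For almost every $t\in(m+b,n-b)$ with $|t|>b$, the slice $S_t$ of $S\cap\widehat M_0$ at $h=t$ is a relative $1$-cycle. The part of $S\cap \widehat M_0$ above this level is a relative homology from $S_t$ to $\tau^ng_\alpha$ if $t>b$, and to $\tau^ng_\alpha+z$ if $t<-b$. In both cases $\bar\chi(S_t)=1$, so $S_t$ has length at least $\delta$. The coarea inequality now gives
\[
\pi(\ell+4)\geq\operatorname{area}(S)\geq\frac{\delta}{\Lambda}\,(n-m-4b).\qedhere
\]
\end{proof}

We need to transport $q$ to the free group $F=F(a,b)$ of rank two, in a way which ignores certain symmetries of $F$. For this we use a non-commutative form of the counting construction of Brooks \cite{Bro}.

Set $e_i=4r+i$, and define a homomorphism $\kappa$ from $\Gamma$ to the free group $F(x,y)$ by
\[
\kappa(s_i)=x^{2i}y^2x^{e_i}y^2x^{2i},\qquad 1\leq i\leq r.
\]
For $w\in\Gamma$ and $u,v\in F$, write $w\langle u,v\rangle$ for the result of substituting $x=u$, $y=v$ in $\kappa(w)$. Put $\bar c=(ab)^{-1}$.

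\begin{lemma}\label{lem:marker}
There are quasimorphisms $q_1,q_2:F\to V$, bounded on the set of all conjugates of powers of $a$, $b$ and $\bar c$, such that, uniformly in $w\in\Gamma$:
\begin{enumerate}
\item $q_1(w\langle a,b\rangle)\approx q(w)$, while $q_1(w\langle u,v\rangle)\approx0$ for the other five ordered pairs $(u,v)$ of distinct elements of $\{a,b,\bar c\}$;
\item $q_2(w\langle a,bab^{-1}\rangle)\approx q(w)$, while $q_2(w\langle a^{-1},b^{-1}a^{-1}b\rangle)\approx0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Define \emph{markers} by $m_i=b^2a^{e_i}b^2$ in the case of $q_1$, and by $m_i=b^{-1}a^{e_i}b$ in the case of $q_2$. Given a reduced word $u\in F$, list the occurrences in $u$ of the words $m_i^{\pm1}$, in the order of their central powers of $a$. Distinct occurrences have disjoint central powers. Let $R(u)\in\Gamma$ be the product of the corresponding letters $s_i^{\pm1}$.

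Then $R(u^{-1})=R(u)^{-1}$. If a concatenation $u'u''$ is reduced, then $R(u'u'')=R(u')\,\theta\,R(u'')$, where $\theta$ records the occurrences that straddle the junction and has bounded length. Any two elements of $F$ can be written as $u'v$ and $v^{-1}u''$ so that these two concatenations and $u'u''$ are all reduced. Since $2V=0$, it follows that $q\circ R$ is a quasimorphism. We take it as $q_1$, respectively $q_2$. Powers of $a$, $b$ and $\bar c$ contain no markers, which gives the boundedness claim.

Now consider the reduced form of $\kappa(w)$. Each letter $s_i^{\pm1}$ of the reduced word $w$ contributes a block $(y^2x^{e_i}y^2)^{\pm1}$. The blocks are separated by powers of $x$ with non-zero even exponents of absolute value at most $4r$. So $R(w\langle a,b\rangle)=w$ for the first set of markers, and $R(w\langle a,bab^{-1}\rangle)=w$ for the second. We check that the remaining words contain no markers.

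In $w\langle b,a\rangle$ all maximal powers of $a$ have exponent $\pm2$. Next, note that all exponents in $\kappa(w)$ have absolute value at least $2$. So after expanding $\bar c=b^{-1}a^{-1}$ in $w\langle a,\bar c\rangle$ or $w\langle\bar c,a\rangle$, consecutive letters $b^{\pm1}$ are separated by a non-zero power of $a$, and $b^{\pm2}$ does not occur. In the same way $a^{\pm2}$ does not occur in $w\langle b,\bar c\rangle$ or $w\langle\bar c,b\rangle$. Finally, in $w\langle a^{-1},b^{-1}a^{-1}b\rangle$ every subword $b^{-1}a^jb$ has $j=\pm2$.
\end{proof}

\section{Holomorphic disks and the positive Hofer length of braids}\label{sec:braid}
Fix a large integer $k\geq 2g+4$. We choose a link $\mathcal L\subset\Sigma$ of $k$ disjoint circles. It consists of the boundaries of $k-2g$ disjoint closed disks $D_i$, and of $g$ further disjoint annuli whose union does not separate $\Sigma$. The remaining region $B_0$ is planar, with $k$ boundary circles. For a small $\eta>0$ we prescribe the areas
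\[
\lambda\ \text{ for each disk},\qquad \lambda-2\eta\ \text{ for each annulus},\qquad \lambda-2\eta(k-1)\ \text{ for }B_0.
\]
Here $\lambda$ is determined by $(k-g+1)\lambda=1+2\eta(k+g-1)$, which says that the total area is $1$. We take $\eta$ so small that all these areas are positive and
\begin{equation}\label{eq:lambda}
\lambda\leq 2/(k-g+1).
\end{equation}
This is an $\eta$-monotone link in the sense of \cite{CGHMSS}.

Choose a complex structure on $\Sigma$ compatible with $\omega$. Let $X=\Sym^k\Sigma$, let $\Delta\subset X$ be the diagonal divisor, and put $\Conf=X\setminus\Delta$. The product of the circles of $\mathcal L$ is a torus $T\subset\Conf$.

The product form on $\Sigma^k$ descends to a positive closed current $\omega_X$ on $X$. It has continuous local potentials and is a smooth K\"ahler form on $\Conf$. Its class is dual to the ample divisor of configurations containing a given point. Decreasing $\eta$ if necessary, we may therefore assume that $[\omega_X]+\eta[\Delta]$ is a K\"ahler class.

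Fix a base point $z=\{z_1,\dots,z_k\}\in T$, with $z_i\in\partial D_i$ for $i\leq k-2g$. The braid group is $B_k=\pi_1(\Conf,z)$. We compose paths from right to left, like maps. A \emph{half twist} is a conjugate of the class of a small positive loop around a smooth point of the irreducible divisor $\Delta$.

If $\gamma$ is a path in $\hams$ from $\id$ to a map fixing $\mathcal L$ pointwise, then $t\mapsto\gamma_t(z)$ defines a braid $\beta(\gamma)$. Recall that $\hams$ is simply connected if $g\geq1$. If $g=0$, its fundamental group has order two and is generated by a full rotation, which has $L^+=1/2$.

\begin{proposition}\label{prop:braid}
Let $\phi\in\hams$ fix $\mathcal L$ pointwise. Then there are a path $\gamma$ from $\id$ to $\phi$, and a braid $\beta'$ represented by a loop in $T$, such that $\beta(\gamma)\beta'$ is a product of at most
\[
\frac k\eta\big(\rho^+(\phi)+\rho^+(\phi^{-1})+1\big)
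\]
half twists.
\end{proposition}
\begin{proof}
Choose paths $\gamma$ to $\phi$ and $\gamma'$ to $\phi^{-1}$, constant near their ends, with
\begin{equation}\label{eq:paths}
L^+(\gamma)+L^+(\gamma')\leq\rho^+(\phi)+\rho^+(\phi^{-1})+1,
\end{equation}
and such that their concatenation is a contractible loop. When $g=0$ the last condition is arranged by adding a full rotation to $\gamma'$ if needed. Fix a contraction of this loop. Let $Z\subset\Conf$ be a compact set containing the images of $T$ under all the diffeomorphisms occurring in $\gamma$, in $\gamma'$ and in the contraction.

\smallskip\noindent\emph{Step 1: a K\"ahler form.} Let $\Omega_0$ be a K\"ahler form in the class $[\omega_X]+\eta[\Delta]$, and write
\[
\omega_X+\eta[\Delta]=\Omega_0+dd^cf
\]
as currents. The function $f$ is smooth on $\Conf$ and tends to $-\infty$ along $\Delta$. Let $f'$ be a regularized maximum of $f$ and a very negative constant. Then $\Omega=\Omega_0+dd^cf'$ is a smooth K\"ahler form, and $f'=f$ near $Z$. In particular $\Omega=\omega_X$ near $Z$.

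If $v:\mathbb D\to X$ is a holomorphic disk with boundary in $Z$, the Poincar\'e--Lelong formula gives
\begin{equation}\label{eq:lelong}
\int v^*\Omega=\int v^*\omega_X+\eta\,(v\cdot\Delta)\geq\eta\,(v\cdot\Delta).
\end{equation}

\smallskip\noindent\emph{Step 2: Floer homology.} We use the following results of \cite[Sections 4 and 5]{CGHMSS} on $\eta$-monotone links. On $\pi_2(X,T)$, the class $[\omega_X]+\eta[\Delta]$ equals $\lambda/2$ times the Maslov class, and the minimal Maslov number is $2$. Each region of $\Sigma\setminus\mathcal L$ defines a Maslov $2$ class, whose boundary in $H_1(T)$ is the sum of the oriented boundary circles of the region. The count of Maslov $2$ disks through a generic point of $T$ is $\pm1$ in each of these classes, and $0$ in all others.

Thus $T$ is a monotone Lagrangian torus in $(X,\Omega)$. Each circle of $\mathcal L$ borders exactly two regions, so the boundaries of the Maslov $2$ disks through a point sum to zero mod $2$. For a monotone torus this implies that the Lagrangian quantum homology $QH(T)$, over the Novikov field with ground field $\F$, is non-zero \cite{BC}.

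For $A\in QH(T)$, let $\nu(A)$ be the supremum, over the pearl cycles representing $A$, of the least exponent of the Novikov variable in the cycle. This is finite for $A\neq0$. Also $\nu(AA')\geq\nu(A)+\nu(A')$, since the product counts configurations of non-negative area. In particular $\nu(1)\leq0$.

\smallskip\noindent\emph{Step 3: a holomorphic disk.} Let $H$ be the normalized Hamiltonian of $\gamma$. Let $K_t$ be a smooth function on $X$ which near $Z$ is given by $\{y_1,\dots,y_k\}\mapsto\sum_iH_t(y_i)$. Its flow moves $T$ through the tori $T_t=\gamma_t(T)$, and $T_1=T$. A \emph{section} for $\gamma$ is a map $v:\mathbb D\to X$ with $v(e^{2\pi it})\in T_t$. Its action
\[
\mathcal A(v)=\int v^*\Omega-\int_0^1K_t\big(v(e^{2\pi it})\big)\,dt
\]
depends only on its homotopy class, and
\begin{equation}\label{eq:action}
\int v^*\Omega\leq\mathcal A(v)+kL^+(\gamma).
\end{equation}

We recall the relative Seidel element $S(\gamma)\in QH(T)$ of \cite{HL, HLL}. Choose a generic almost complex structure on $X\times\mathbb D$ which makes the projection to $\mathbb D$ holomorphic and is $\Omega$-tame on the fibers. Then $S(\gamma)$ is represented by the count of pseudo-holomorphic sections followed by pearl trajectories. We weight each configuration by the exponent $\mathcal A(v)$ plus the area of its pearls. The element $S(\gamma)$ is independent of the choices, is multiplicative under concatenation, and is invariant under homotopy up to the shift in action.

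For our contractible loop there is no shift. Indeed, the contraction carries $z$ along a disk in $Z$. The action of this disk is the sum of the actions of $k$ orbits of a contractible loop in $\hams$, each capped by the contraction. These actions vanish because the Hamiltonians are normalized. Hence
\[
S(\gamma')S(\gamma)=1,\qquad\text{and so}\qquad \nu(S(\gamma))+\nu(S(\gamma'))\leq0.
\]

For each generic almost complex structure, the cycle representing $S(\gamma)$ has a term with exponent at most $\nu(S(\gamma))$. So there is a pseudo-holomorphic section with action at most $\nu(S(\gamma))$. Let these structures converge to the integrable product structure on $X\times\mathbb D$. They are eventually all tamed by one symplectic form for which the boundary condition is Lagrangian, namely a coupling form plus a large multiple of the area form of $\mathbb D$.

By Gromov compactness, a subsequence of the sections converges to a holomorphic section together with bubbles in the fibers. The bubbles have positive area. We obtain a holomorphic section $v$ for $\gamma$ with $\mathcal A(v)\leq\nu(S(\gamma))$, and in the same way a holomorphic section $v'$ for $\gamma'$. Since $\int v'^*\Omega\geq0$, adding the two inequalities \eqref{eq:action} gives
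\begin{equation}\label{eq:area}
\int v^*\Omega\leq k\big(L^+(\gamma)+L^+(\gamma')\big).
\end{equation}

\smallskip\noindent\emph{Step 4: the braid.} By \eqref{eq:paths}, \eqref{eq:lelong} and \eqref{eq:area}, the number $N=v\cdot\Delta$ obeys the stated bound. Near each intersection point, perturb $v$ by a small generic translation in a holomorphic chart, cut off where $v$ is away from $\Delta$. The new disk meets $\Delta$ transversely and positively in $N$ smooth points. So its boundary is a product of $N$ half twists.

That boundary has the form $t\mapsto\gamma_t(y(t))$, where $y$ is a loop in $T$ because $\phi$ fixes $T$ pointwise. It is therefore freely homotopic to $\beta(\gamma)\beta'$, with $\beta'$ the class of $y$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}
We keep the notation of the previous section, and take $k$ even.

\subsection{The diffeomorphisms}
We choose two simple loops $x,y$ based at $z_1$, which apart from $z_1$ are disjoint and lie in the interior of $B_0$.
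\begin{itemize}
\item If $g=0$, they go counterclockwise around $D_2$ and $D_3$ respectively, and enclose no other disk.
\item If $g=1$, they run in the same direction parallel to the annulus, and $D_2$ is the only disk between them.
\item If $g\geq2$, we view $\Sigma$ as the double of a disk with $g$ holes, and take the annuli to be neighborhoods of the boundaries of the holes. Then $x$ and $y$ lie in one sheet and go around the first and second hole respectively.
\end{itemize}

A thin neighborhood of $x\cup D_1$ is an annulus of area $A<2\lambda$, which misses the other components of $\mathcal L$. Give it coordinates $(p,\theta)\in(0,A)\times\mathbb R/\mathbb Z$ with $\omega=dp\wedge d\theta$. Take a compactly supported function of $p$, of oscillation at most $A$, which has constant slope $\pm1$ on $D_1$. With the right sign, its time one flow carries $D_1$ once along $x$. The time one map $\Phi(x)$ fixes $\mathcal L$ pointwise, and $\|\Phi(x)\|\leq2\lambda$. Define $\Phi(y)$ in the same way.

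This gives a homomorphism $\Phi:F(x,y)\to\hams$. For $w\in\Gamma$ put $\Phi_w=\Phi(\kappa(w))$. This map comes with an isotopy whose braid $\beta_w$ moves $z_1$ along the loop $\kappa(w)$ and keeps the other points still. We set
\[
\phi_n=\Phi_{\alpha_n}.
\]

The words $\kappa(\alpha)$ and $\kappa(p_j)$ do not depend on $k$. So by Lemma \ref{lem:small} and conjugation invariance, the norms of $\phi_0$, $\phi_n^2$ and $\phi_{n+1}\phi_n^{-1}$ are at most $C_0\lambda$, with $C_0$ independent of $k$ and $n$. By \eqref{eq:lambda} we can fix $k$ so that $C_0\lambda\leq\epsilon$. This proves (1) and (2). From now on constants may depend on $k$ and $\eta$.

\subsection{A quasimorphism on the braid group}
\begin{lemma}\label{lem:Q}
There is a quasimorphism $Q:B_k\to V$ such that
\[
Q(\beta(\gamma)\beta')\approx q(w),
\]
uniformly over all $w\in\Gamma$, all paths $\gamma$ from $\id$ to $\Phi_w$, and all braids $\beta'$ represented by loops in $T$.
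\end{lemma}
\begin{proof}
In each case we shall give a finite covering $E\to\Conf$ and a map $f:E\to Y$, where $\pi_1(Y)=F$. For each point $\xi\in E$ over $z$, fix a path from $f(\xi)$ to the base point of $Y$. Given $\beta\in B_k$, lift it to a path starting at $\xi$, apply $f$, and close up using the fixed paths. This gives elements $f_\xi(\beta)\in F$ satisfying
\[
f_\xi(\beta_1\beta_2)=f_{\beta_2\xi}(\beta_1)\,f_\xi(\beta_2).
\]
Hence the transfer
\[
Q(\beta)=\sum_\xi q_i(f_\xi(\beta))
\]
is a quasimorphism. We take $i=2$ if $g=1$, and $i=1$ otherwise.

It remains to find the conjugacy classes of the elements $f_\xi(\beta)$ for $\beta=\beta(\gamma)\beta'$. Motion of a point along $\partial D_j$ is null-homotopic in $\Conf$. So we may assume that $\beta'$ only moves points along the boundaries of the annuli. If $g\geq1$ we have $\beta(\gamma)=\beta_w$.

\smallskip\noindent\emph{The case $g\geq2$.} Let $E$ be the space of configurations with one marked point. Fold $\Sigma$ onto the disk with $g$ holes, and fill in all but the first two holes to get $Y$. Let $f$ be the image of the marked point, and let $a,b$ be the images of $x,y$.

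When the marked point is $z_1$, the element $f_\xi(\beta)$ is conjugate to $w\langle a,b\rangle$. Otherwise it is conjugate to a power of $a$ or of $b$. Lemma \ref{lem:marker}(1) gives $Q(\beta)\approx q(w)$.

\smallskip\noindent\emph{The case $g=1$.} Identify $\Sigma$ smoothly with $\mathbb R^2/\mathbb Z^2$, so that the annulus is bounded by horizontal circles. Let $E$ be the space of configurations with an ordered pair of distinct marked points. Let $f$ be their difference, which lies in $Y=\Sigma\setminus\{0\}$.

The loops $x,y$ generate the fundamental group of the pair of pants obtained by cutting $\Sigma\setminus\{z_2\}$ along a boundary circle of the annulus. So there is a basis $a,b$ of $\pi_1(Y)$ for which the pair $(z_1,z_2)$ contributes a conjugate of $w\langle a,bab^{-1}\rangle$. The map $-\id$ of $Y$ acts on $F$, up to conjugation, by inverting $a$ and $b$. So the pair $(z_2,z_1)$ contributes a conjugate of $w\langle a^{-1},b^{-1}a^{-1}b\rangle$.

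Every other pair contributes a conjugate of a power of $a$. If one of its points lies on a horizontal circle of $\mathcal L$, the other point avoids that circle, so the difference avoids the horizontal circle through $0$. If the pair consists of $z_1$ and a point $z_j\in\partial D_j$ with $j\geq3$, then $x$ and $y$ are homotopic in $\Sigma\setminus\{z_j\}$, and each is a simple loop in the horizontal class. The remaining pairs do not move. Lemma \ref{lem:marker}(2) gives $Q(\beta)\approx q(w)$.

\smallskip\noindent\emph{The case $g=0$.} Identify $\Sigma$ with $\mathbb{CP}^1$. Let $E$ be the space of configurations with an ordered quadruple of distinct marked points, the order being taken up to the Klein four-group. Let $f$ be the cross-ratio, which lies in $Y=\mathbb{CP}^1\setminus\{0,1,\infty\}$. Let $a,b,\bar c$ be the standard loops around the three punctures. The braids $\beta(\gamma)$ and $\beta_w$ differ at most by a full rotation, and a rotation does not change $f$. So we may take $\beta=\beta_w$.

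Each four-element subset of $z$ gives six points $\xi$. The corresponding values of $f$ are permuted by the anharmonic group. Up to conjugation, this group acts on $F$ by sending $(a,b)$ to the six ordered pairs $(u,v)$ of distinct elements of $\{a,b,\bar c\}$.

So a subset $\{z_1,z_2,z_3,z_j\}$ contributes conjugates of the six words $w\langle u,v\rangle$, once each. There are $k-3$ such subsets. For any other subset, either nothing moves or at least one of $x,y$ becomes trivial. In these cases we get conjugates of powers of $a$, $b$ or $\bar c$. Lemma \ref{lem:marker}(1) gives $Q(\beta)\approx(k-3)\,q(w)$. This equals $q(w)$, since $k$ is even.
\end{proof}

\subsection{The lower bound}
Apply Proposition \ref{prop:braid} to $\Phi_w$. By Lemma \ref{lem:Q} and \eqref{eq:conj}, there is a constant $C_1$ such that
\[
|q(w)|\leq C_1\big(\rho^+(\Phi_w)+\rho^+(\Phi_w^{-1})+1\big)\quad\text{for all }w\in\Gamma.
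\]
Take $w=\alpha_n\alpha_m^{-1}$, so that $\Phi_w=\phi_n\phi_m^{-1}$. The inverse $\Phi_w^{-1}$ is conjugate to
\[
\phi_n^{-1}\phi_m=\phi_n^{-2}\,\Phi_w\,\phi_m^2.
\]
By part (1) it follows that $\rho^+(\Phi_w^{-1})\leq\rho^+(\Phi_w)+2\epsilon$. Hence
\[
|q(\alpha_n\alpha_m^{-1})|\leq C_1\big(2\rho^+(\phi_n\phi_m^{-1})+2\epsilon+1\big),
\]
and Proposition \ref{prop:q} gives part (3).
\qed

\section{Proofs of the corollaries}
\begin{proof}[Proof of Corollary \ref{cor:scale}]
Apply Theorem \ref{thm:main} with $\epsilon/6$ in place of $\epsilon$. Join $\id,\phi_0,\phi_1,\dots$ in succession by paths of Hofer length less than $\epsilon/3$. The Hofer norm is continuous and unbounded along the resulting ray, so it takes the value $R$ at some point $\phi$. This point is within $\epsilon/3$ of some $\phi_n$. By bi-invariance,
\[
\|\phi^2\|\leq\|\phi_n^2\|+2d(\phi,\phi_n)<\epsilon.\qedhere
\]
\end{proof}

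\begin{proof}[Proof of Corollary \ref{cor:cone}]
Apply Theorem \ref{thm:main} with $\epsilon=1$. Suppose that the cone is defined by an ultrafilter and by scales $R_j\to\infty$. For $t\in\mathbb R$, let $\iota_t$ be the point represented by the sequence $(\phi_{\lfloor tR_j\rfloor})_j$. By (2) and (3), $\iota_0$ is the identity, and the distance from $\iota_t$ to $\iota_{t'}$ lies between $c|t-t'|$ and $|t-t'|$. By (1), $\iota_t^2$ is the identity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:curv}]
Let $d$ denote either distance. Theorem \ref{thm:main} gives elements $\phi$ with $d(\id,\phi^2)\leq1$ and with $R=d(\id,\phi)$ arbitrarily large. By bi-invariance, $d(u,\phi u)=R$ for every $u$.

(1) Suppose that $\mu$ is a coarse mean, and put $u=\mu(\id,\phi)$. In the list
\[
\phi u,\quad \mu(\phi,\phi^2),\quad \mu(\phi,\id),\quad u,
\]
consecutive terms are at distance bounded independently of $\phi$. So $R$ is bounded, a contradiction.

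(2) A rough $CAT(k)$ space with $k\leq0$ is a length space in which triangles with almost minimizing sides satisfy the Euclidean comparison inequality up to a fixed additive error \cite{BF}. Let $\gamma$ be an almost minimizing path from $\id$ to $\phi$, with midpoint $u$. Consider a triangle with vertices $\id,\phi,\phi^2$, two of whose sides are $\gamma$ and $\phi\gamma$. Its comparison triangle is isosceles, with base at most $1$. So the comparison points of $u$ and $\phi u$ are at bounded distance, while $d(u,\phi u)=R$. This is again a contradiction.

(3) The proof of Corollary \ref{cor:cone} applies to both distances, so each cone has an element of order two. Left multiplication by this element is an isometric involution with no fixed point. But an isometric involution of a uniquely geodesic space fixes the midpoint of any orbit. An isometric involution of an injective space also has a fixed point \cite{Lang}.
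\end{proof}

\end{document}
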